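\documentclass{article}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{asm}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\supp}{\mathop{\mathrm{supp}}}
\newcommand{\Ran}{\mathop{\mathrm{Ran}}}
\newcommand{\RE}{\mathrm{Re}\,}
\newcommand{\IM}{\mathrm{Im}\,}

\begin{document}

\title{The Keldysh ionization formula for atoms and molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The probability that a laser pulse ionizes an atom or a molecule is studied when the frequency and the field strength tend to zero with a fixed ratio. We treat the many-electron Coulomb Hamiltonian and linearly polarized pulses with non-negative Fourier transform. An exponential upper bound is proved for every discrete bound state. Under a condition on the ionization thresholds, we prove the asymptotic formula of Keldysh and Perelomov--Popov--Terent'ev, including its prefactor. For ground states with one or two electrons, the condition holds and the prefactor is positive.
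\end{abstract}

\section{Introduction}
We study ionization by a laser pulse for the many-body Stark Hamiltonian with a time-dependent field,
\[
P(s)=H-h\EE(s)X,\qquad
H=\sum_j\Bigl(-\frac12\Delta_j+V(x_j)\Bigr)+\sum_{j<k}\frac1{|x_j-x_k|},
\]
on $\mathcal H_N=\bigwedge^N L^2(\RR^3;\CC^2)$. Here $x_j=(x_j^1,x_j^2,x_j^3)$ and $X=\sum_jx_j^1$. The potential $V(y)=-\sum_l Z_l|y-\mathbf R_l|^{-1}$ comes from finitely many fixed nuclei with $Z_l>0$. The variable $s$ is $h$ times the physical time, so the Schr\"odinger equation reads
\begin{equation}\label{eq}
ih\partial_s\psi=P(s)\psi .
\end{equation}
Both the frequency and the strength of the field are of order $h$, and we let $h\to+0$. The pulse shape is fixed and satisfies the following.

\begin{asm}\label{asm-1}
$\EE(s)=\int_\RR e^{i\lambda s}\varrho(\lambda)d\lambda$, where $\varrho\ge0$ is even and not identically zero, and $e^{\sigma\lambda}\varrho(\lambda)$ is a Schwartz function for every $\sigma\in\RR$.
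\end{asm}

An example is $\EE(s)=\EE_0e^{-(s/s_0)^2}\cos s$ with $\EE_0,s_0>0$. The function $\EE$ is entire and decays rapidly in horizontal strips. We set
\[
A(s)=\int_0^s\EE(s')ds',\qquad A_\infty=A(+\infty)\ge0,\qquad b(\sigma)=-iA(i\sigma).
\]
Then $b$ is a strictly convex increasing bijection of $[0,\infty)$.

Let $\Sigma_n$ be the bottom of the spectrum of the same molecule with $N-n$ electrons, where $\Sigma_N=0$. By the HVZ theorem, $\Sigma_n$ is non-decreasing in $n$ and $\Sigma:=\Sigma_1=\inf\sigma_{\rm ess}(H)$. We fix an eigenvalue $E<\Sigma$ of $H$, its eigenprojection $\Pi$, and a normalized $\phi\in\Ran\Pi$. Every solution of \eqref{eq} has limits $\psi_\pm=\lim_{s\to\pm\infty}e^{isH/h}\psi(s)$. The ionization probability is
\[
\mathcal I(h)=\|1_{[\Sigma,\infty)}(H)\psi_+\|^2,\qquad\text{where }\psi_-=\phi .
\]
We put $\Lambda(\beta)=\min_{1\le n\le N}(\Sigma_n-n\beta^2/2)$, and define $\sigma_*>0$ and $S>0$ by
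\[
\Lambda(b(\sigma_*))=E,\qquad S=\int_0^{\sigma_*}\bigl(\Lambda(b(\sigma))-E\bigr)d\sigma .
\]
Our first result holds for every molecule and every such $\phi$.

\begin{thm}\label{thm-1}
Under Assumption~\ref{asm-1}, $\ \limsup_{h\to+0}h\log\mathcal I(h)\le-2S$.
\end{thm}

For the exact asymptotics we need a second assumption.

\begin{asm}\label{asm-2}
(i) $\Sigma_n-E>n(\Sigma-E)$ for $2\le n\le N$.
(ii) $\Pi X\phi=d\phi$ for some $d\in\RR$.
\end{asm}

Condition (i) says that removing $n$ electrons costs more than $n$ times as much as removing one. Condition (ii) only selects a basis of $\Ran\Pi$. We set
\[
\kappa=\sqrt{2(\Sigma-E)},\qquad Q=\sum_lZ_l-N+1,\qquad \nu=Q/\kappa .
\]
By (i), $\Lambda(\beta)=\Sigma-\beta^2/2$ for $|\beta|\le\kappa$. Hence
\[
b(\sigma_*)=\kappa,\qquad S=\frac12\int_0^{\sigma_*}(\kappa^2-b(\sigma)^2)d\sigma .
\]
The prefactor involves $\EE_*=\EE(i\sigma_*)$, the number $\sigma_1=\sigma_*-\kappa/\EE_*>0$, and
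\[
\ell(\sigma)=\int_\sigma^{\sigma_*}b(\sigma')d\sigma',\qquad
L=\sigma_*\exp\int_0^{\sigma_*}\Bigl(\frac{\kappa}{\ell(\sigma)}-\frac1{\sigma_*-\sigma}\Bigr)d\sigma .
\]
We also set
\[
Y(s)=\ell(0)+\int_0^sA(s')ds',\qquad
\eta_*(\xi)=e^{-\frac12\sigma_1(\xi^1)^2-\frac12\sigma_*((\xi^2)^2+(\xi^3)^2)} .
\]
If $A_\infty>0$, we put $\vartheta=1$. If $A_\infty=0$, we let $\vartheta\in(0,1]$ be the probability of $\{\xi\in\RR^3\mid|\xi|^2\ge2Q/Y(\infty)\}$ for the density $\eta_*^2/\|\eta_*\|^2$.

Finally, we write $x'=(x_2,\dots,x_N)$, $X'=X-x_1^1$ and $e_1=(1,0,0)$. Let $H'$ be the Hamiltonian of the ion with $N-1$ electrons. It acts on $\CC^2\otimes\mathcal H_{N-1}$, where $\CC^2$ carries the spin of the first electron. Let $\Pi'$ be the projection onto $\ker(H'-\Sigma)$, which has finite rank by (i), and let $D=\Pi'X'\Pi'$. The main result is as follows.

\begin{thm}\label{thm-2}
Under Assumptions~\ref{asm-1} and~\ref{asm-2}, the following hold.

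(i) Put $x_1=re_1+\sqrt r\,\omega$. As $r\to\infty$, the function $|x_1|^{1-\nu}e^{\kappa|x_1|}\phi(x_1,x')$ converges in $L^2_{\rm loc}(d\omega\,dx')$ to a vector $\phi_\infty\in\Ran\Pi'$ independent of $\omega$.

(ii) As $h\to+0$,
\[
\mathcal I(h)=\left(\frac{\pi^{3/2}N\vartheta\,\|e^{\kappa(D-d)}\phi_\infty\|^2}{\kappa\,\EE_*\sigma_*\sqrt{\sigma_1}}+o(1)\right)
h^{1/2}\Bigl(\frac{\kappa L}{h}\Bigr)^{2\nu}e^{-2S/h}.
\]
\end{thm}

\begin{thm}\label{thm-3}
If $N\le2$ and $E=\inf\sigma(H)<\Sigma$, then Assumption~\ref{asm-2} holds and $\phi_\infty\ne0$.
\end{thm}

In particular, Theorem~\ref{thm-2} gives the exact leading term for the ground states of $\mathrm H$, $\mathrm H_2^+$, $\mathrm{He}$ and $\mathrm H_2$ with no spectral hypothesis.

\begin{remark}
Let $\EE(s)=\EE_0e^{-(s/s_0)^2}\cos s$. The frequency is $h$, the peak field is $h\EE_0$, and the Keldysh parameter $\gamma=\kappa/\EE_0$ is any positive number. As $s_0\to\infty$, we have $L\to2\gamma$ and
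\[
2S\to\kappa^2\left[\Bigl(1+\frac1{2\gamma^2}\Bigr)\operatorname{arsinh}\gamma-\frac{\sqrt{1+\gamma^2}}{2\gamma}\right].
\]
These give the Coulomb factor of \cite{PP} and the exponent of \cite{Ke}. The limit $h\to+0$ is taken first, so only the central half cycle contributes.
\end{remark}

\begin{remark}
For any $N\ge2$, Assumption~\ref{asm-2}(i) holds if $\Sigma_2>\Sigma_1$ and $E$ is close to $\Sigma$. It holds for a ground state if all later ionization energies exceed the first one. For ground states with $N\ge3$ we prove neither this inequality nor $\phi_\infty\neq0$. Both are properties of $H$ alone. If $\phi_\infty=0$, as can happen by symmetry, Theorem~\ref{thm-2} is only an upper bound.
\end{remark}

Many-body Stark resonances were studied in \cite{HS}, \cite{Si}. Kameoka \cite{Ka} showed that, for a class of smooth potentials, they can be computed with a complex absorbing potential. One of the main uses of their widths is to estimate ionization by a laser, by integrating the static width along the pulse. For hydrogen the static width is known asymptotically \cite{HaS}, and this procedure gives $\kappa^3/(3\EE(0))$ in place of $S$. Since $b'(\sigma)>\EE(0)$ for $\sigma>0$, we have $S<\kappa^3/(3\EE(0))$. Thus in our regime the true probability is exponentially larger than the one obtained from Stark resonances.

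The correct exponent was predicted by Keldysh \cite{Ke}, and the prefactor in \cite{PPT}, \cite{PP}. See \cite{Po} for general pulse shapes and \cite{Pop} for the status of the approximations involved. Structure factors containing the dipoles of the molecule and the ion appear in the formal static theory \cite{TMM}. The factor $\vartheta$ accounts for capture into Rydberg states, which was observed in \cite{Nu}. To our knowledge, the formula has not been derived rigorously from the Schr\"odinger equation before, even for hydrogen.

Rigorous work on oscillating fields covers other questions: resonances at fixed frequency \cite{Ya}, spectral and scattering theory \cite{MS}, \cite{Sk}, and very intense pulses \cite{FPS}. The closest results are the exponential adiabatic theorems \cite{JP}, \cite{Ne}, and especially \cite{Ma}, whose rate is of the same nature as $S$. These bound the transition across one spectral gap. Exact asymptotics are known for transitions between isolated levels \cite{JKP}. In our problem the final states lie in the continuum, and infinitely many eigenvalues may lie between $E$ and $\Sigma$.

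We use complex time, as in \cite{PP} and \cite{JKP}, together with Agmon estimates \cite{Ag}. As in \cite{Ka}, a many-body partition of unity shows that adding a compactly supported potential $K$ removes the unwanted spectrum. The main point is that a rough bound, with a loss $e^{\ve/h}$, suffices to reduce the problem to the imaginary-time evolution for $H+K$. That evolution can then be computed with relative error $o(1)$.

Section~2 treats the evolution in complex time and proves Theorem~\ref{thm-1}. Section~3 derives Theorem~\ref{thm-2}(ii) from the main estimate, Proposition~\ref{main}. Section~4 proves that estimate, along with Theorem~\ref{thm-2}(i) and Theorem~\ref{thm-3}.

\section{Evolution in complex time}
Only Assumption~\ref{asm-1} is used in this section. Inner products are antilinear in the first variable, and $p_j=-i\nabla_j$. For $a\in\CC$, we set
\[
H[a]=H+a\sum_jp_j^1+Na^2/2
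\]
on the Sobolev space $H^2$. This equals $e^{-iaX}He^{iaX}$ for real $a$. The substitution $\tilde\psi=e^{-iA(s)X}\psi$ turns \eqref{eq} into $ih\partial_s\tilde\psi=H[A(s)]\tilde\psi$, which has a unitary propagator $\tilde U(s,s')$ for real $s,s'$. We set
\[
U(s,s')=e^{iA(s)X}\tilde U(s,s')e^{-iA(s')X}.
\]
For Schwartz data, Gronwall's inequality for the energy bounds $\tilde\psi(s)$ in $H^1$, and then $\|x\psi(s)\|=\OO_h(\langle s\rangle)$. Since $A(s)\mp A_\infty$ decays rapidly as $s\to\pm\infty$, Cook's argument shows that $\psi_\pm$ exist and that the maps $\psi(0)\mapsto\psi_\pm$ are unitary.

For $\IM s<\IM s'$ the equation is parabolic. The free propagator is the Fourier multiplier $\exp(-\frac i{2h}\int_{s'}^s\sum_j(p_j+Ae_1)^2)$. By Hardy's inequality, its product with the Coulomb potential is $\OO_h(|s-s'|^{-1/2})$ when $s-s'$ stays in a bounded part of a closed subsector of the lower half plane. So the Dyson series along the segment from $s'$ to $s$ converges. Its sum $\tilde U(s,s')$ is holomorphic in both variables, maps into $H^2$, and satisfies the usual differential equations and the composition law. Duhamel's formula gives, for bounded $a$ and $s$ in a horizontal strip,
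\begin{equation}\label{freeze}
\|\tilde U(s-ihT,s)-e^{-TH[a]}\|\le C_T\sup_{0\le t\le T}|A(s-iht)-a| .
\end{equation}
Constant complex vectors may be added to the momenta in the series. Hence $U(s,s')$ preserves the property that $e^{k|x|}u\in L^2$ for all $k$, and likewise with $|X|$ in place of $|x|$. This justifies the weighted estimates below. The same facts hold for the propagator $U_K$ of $P(s)+K$, where $K$ is a bounded function.

A solution $\chi$ of \eqref{eq} extends to $\IM s<0$ by $\tilde\chi(s)=\tilde U(s,\tau)\tilde\chi(\tau)$, which does not depend on $\tau\in\RR$. By \eqref{freeze}, for fixed $h$ and $\IM s\le0$,
\begin{equation}\label{limits}
\tilde\chi(s)-e^{\mp iA_\infty X}e^{-isH/h}\chi_\pm\to0\qquad(\RE s\to\pm\infty).
\end{equation}
The positivity of $\varrho$ gives, for $\sigma\ge0$,
\begin{equation}\label{beta}
\beta(\tau,\sigma):=\IM A(\tau+i\sigma)=\int\varrho(\lambda)\cos(\lambda\tau)\frac{\sinh\lambda\sigma}{\lambda}d\lambda,
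\qquad|\beta(\tau,\sigma)|\le b(\sigma).
\end{equation}

\begin{lemma}\label{lem-K}
For any $\ve>0$ there exist $R>1$ and a symmetric $0\le K\in C_c^\infty(\RR^{3N})$ such that
\begin{equation}\label{IMS}
H+K\ge\Sigma_{n(x)}-\ve,\qquad n(x)=\max\bigl\{1,\#\{j\mid|x_j|>R\}\bigr\}.
\end{equation}
Moreover, let $s(t)=s(0)-iht$ and $\partial_tw=-(P(s(t))+K)w$. Let $F(t,x)$ be real, symmetric, Lipschitz in $x$ and locally Lipschitz in $t$. If
\[
\partial_tF+h\RE\EE(s(t))X+\tfrac12|\nabla F|^2-\Sigma_{n(x)}\le\gamma(t)
\]
almost everywhere, then $\|e^Fw\|\exp(-\int_0^t(\gamma+\ve))$ is non-increasing.
\end{lemma}

\begin{proof}
Take a smooth partition $\chi_0^2+\chi_1^2=1$ on $\RR^3$ at scale $R$, with $\chi_0$ supported in $|y|\le R$ and $\chi_1$ in $|y|\ge R/2$. For $I\subset\{1,\dots,N\}$, put $J_I=\prod_{j\in I}\chi_1(x_j)\prod_{j\notin I}\chi_0(x_j)$. The function $J_Iu$ is antisymmetric in the electrons outside $I$. We use the IMS formula and drop the kinetic energies and repulsions which involve an electron in $I$. This gives
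\[
(u,Hu)\ge\sum_I(\Sigma_{|I|}-C/R)\|J_Iu\|^2 .
\]
If $I\ne\emptyset$, then $|I|\ge n(x)$ on $\supp J_I$. So \eqref{IMS} holds for large $R$ with $K=(\Sigma_1-\Sigma_0)J_\emptyset^2$. The second assertion follows by differentiating $\|e^Fw\|^2$ and using $\RE(e^FHe^{-F})=H-\frac12|\nabla F|^2$.
\end{proof}

We set $\theta(y)=(|y|-R)_+\,y/|y|$ and $X_R=\sum_je_1\cdot\theta(x_j)$. The map $\theta$ is $1$-Lipschitz and vanishes for $|y|\le R$. Thus $|\nabla X_R|^2\le n(x)$, while $|X-X_R|\le NR$. The next lemma is a version of the Combes--Thomas argument \cite{CT}.

\begin{lemma}\label{lem-CT}
The spectrum of $H[a]$ in $\{\RE z<\Lambda(\IM a)\}$ consists of the eigenvalues $E_j$ of $H$ in this half plane, and they are semisimple. The Riesz projection $\Pi_j[a]$ and the reduced resolvent $\cR_j[a]$ at $E_j$ are holomorphic in the strip $\{a\mid\Lambda(\IM a)>E_j\}$.
\end{lemma}

\begin{proof}
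The operator $H[a]+K$ is similar to $e^F(H+K)e^{-F}$ with $F=(\IM a)X_R$. By \eqref{IMS}, the real part of the latter is at least $\Lambda(\IM a)-\ve$. Since $K$ is relatively compact and $\ve$ is arbitrary, $H[a]$ has discrete spectrum in the stated half plane. The family $H[a]$ is analytic, and real translations of $a$ are unitary equivalences. So the discrete eigenvalues are constant along the segment from $a$ to $\RE a$, along which the half plane grows. The identity $(H[a]-E_j)\Pi_j[a]=0$ extends from real $a$.
\end{proof}

We now show that a solution which ends in $[\Sigma,\infty)$ grows in complex time only as fast as the essential spectrum allows.

\begin{prop}\label{apriori}
Let $\chi$ solve \eqref{eq} with $\|\chi\|=1$ and $\chi_+\in\Ran1_{[\Sigma,\infty)}(H)$. For any $\ve>0$ and all small $h$, uniformly in $\chi$ and $0\le\sigma\le\sigma_*$,
\[
M(\sigma):=\sup_{\tau\in\RR}\|\tilde\chi(\tau-i\sigma)\|\le\exp\frac1h\Bigl(\ve-\int_0^\sigma\Lambda(b(\sigma'))d\sigma'\Bigr).
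\]
\end{prop}

\begin{proof}
Since $\RE H[A(s)]$ is bounded below, $M(\sigma')\le e^{C(\sigma'-\sigma)/h}M(\sigma)$ for $\sigma'\ge\sigma$. In particular $M$ is finite. Fix $\delta>0$. Only finitely many eigenvalues of $H$ lie below $\Sigma-\delta$.

Suppose that $E_j\le\Lambda(b(\sigma))-\delta$. On the line $\IM s=-\sigma$, we write $\Pi_j$ and $\cR_j$ for their values at $a=A(s)$. They are defined by \eqref{beta} and Lemma~\ref{lem-CT}, and their derivatives in $s$ are bounded and integrable, uniformly in $\sigma$. Put $u=e^{iE_js/h}\tilde\chi$. Then $\Pi_j\partial_su=0$ and $(1-\Pi_j)u=ih\cR_j\partial_su$. Hence, with $T_j=(\partial_s\Pi_j)\cR_j$,
\[
\partial_s(\Pi_ju-ihT_ju)=(\partial_s\Pi_j)\Pi_ju-ih(\partial_sT_j)u .
\]
By \eqref{limits}, $\Pi_ju\to0$ as $\RE s\to+\infty$. Since $|e^{iE_js/h}|$ is constant on the line, Gronwall's inequality gives
\begin{equation}\label{slave}
\|\Pi_j\tilde\chi(\tau-i\sigma)\|\le ChM(\sigma)\qquad(\tau\in\RR).
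\end{equation}

Let $\Pi^\sigma[a]$ be the sum of $\Pi_j[a]$ over these $j$. If $|\IM a|\le b(\sigma)$, the spectrum of $H[a]$ on the kernel of $\Pi^\sigma[a]$ lies in $\RE z\ge\Lambda(b(\sigma))-\delta$. The semigroup is analytic, so for bounded $a$ and all $T\ge0$,
\[
\|e^{-TH[a]}(1-\Pi^\sigma[a])\|\le Ce^{-T(\Lambda(b(\sigma))-2\delta)} .
\]
The constant is uniform by compactness, because the set of indices changes at only finitely many $\sigma$. With \eqref{freeze} and \eqref{slave} we obtain
\[
M(\sigma+hT)\le\bigl(Ce^{-T(\Lambda(b(\sigma))-2\delta)}+C_Th\bigr)M(\sigma)\le e^{-T(\Lambda(b(\sigma))-3\delta)}M(\sigma),
\]
if $T$ is fixed large and $h$ is small. We iterate this from $M(0)=1$ and choose $3\delta\sigma_*<\ve$.
\end{proof}

For $s=\tau+i\sigma$ with $\sigma\ge0$, we define $(\chi(\bar s),u)=(\tilde\chi(\bar s),e^{-iA(s)X}u)$. Then
\begin{equation}\label{pair}
|(\chi(\bar s),u)|\le M(\sigma)\|e^{\beta(\tau,\sigma)X}u\| .
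\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-1}]
Let $\chi$ be as in Proposition~\ref{apriori} and let $s=\tau+i\sigma_*$. By \eqref{limits},
\begin{equation}\label{amp}
(\chi_+,\psi_+)=(\chi_-,\phi)=\lim_{\tau\to-\infty}(\chi(\bar s),e^{-iEs/h}\phi).
\end{equation}
Since $\beta(\tau,\sigma_*)\to0$ and $\phi$ decays exponentially, the modulus of the limit is at most $e^{E\sigma_*/h}M(\sigma_*)\le e^{(\ve-S)/h}$. The supremum over $\chi$ is $\mathcal I(h)^{1/2}$.
\end{proof}

\section{The Keldysh formula}
From now on both assumptions are in force. We write $s_\tau=\tau+i\sigma_*$. By \eqref{beta}, we can fix $\tau_0>0$ such that, for $|\tau|\le\tau_0$,
\begin{equation}\label{tau0}
\partial_\sigma\beta>0\ \text{ on }[0,\sigma_*],\qquad\int_0^{\sigma_*}(b^2-\beta^2)d\sigma\ge c\tau^2 .
\end{equation}
The mean value $m(\tau)=\sigma_*^{-1}\int_0^{\sigma_*}\beta\,d\sigma$ is then at least some $c_1>0$. The inequality in \eqref{beta} is strict for $\tau\ne0$ and $\sigma>0$, and $\beta\to0$ as $|\tau|\to\infty$. So we can fix $\kappa_0<\kappa$ such that
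\begin{equation}\label{kappa0}
|\beta(\tau,\sigma_*)|\le\kappa_0\quad(|\tau|\ge\tau_0),\qquad
0\le\beta(\tau,\sigma_*)-m(\tau)\le\kappa_0\quad(|\tau|\le\tau_0).
\end{equation}

Let $U_0$ be the propagator of $-\frac12\Delta-h\EE(s)x^1$ on $\RR^3$, and let $\delta_0$ be the Dirac mass at the origin. We denote by $\iota$ the antisymmetrizing projection multiplied by $N$. With $K$ from Lemma~\ref{lem-K}, we set
\[
W_\tau=e^{E\sigma_*/h}U_K(\tau,s_\tau).
\]
The main estimate describes this passage under the barrier.

\begin{prop}\label{main}
Let $\ve$ in Lemma~\ref{lem-K} be fixed small enough. For $|\tau|\le\tau_0$ and small $h$,
\[
\|W_\tau K\|\le Ch^{3/4-\nu}e^{-S/h}e^{-c\tau^2/h}.
\]
Moreover, Theorem~\ref{thm-2}(i) holds, and for $\tau=\OO(\sqrt h)$,
\[
W_\tau K\phi=2\pi\Bigl(\frac{\kappa L}h\Bigr)^\nu e^{-\kappa^2\sigma_*/2h}\,
\iota\bigl(U_0(\tau,s_\tau)\delta_0\otimes e^{\kappa D}\phi_\infty\bigr)+o(h^{3/4-\nu}e^{-S/h})
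\]
in $\mathcal H_N$.
\end{prop}

We prove this in Section~4. To apply it, we first construct a bound state on the line $\IM s=\sigma_*$ by optimal truncation, as in \cite{Ne}.

\begin{lemma}\label{lem-super}
There exist $c>0$ and a $C^1$ family $\varphi(\tau)\in H^2$, with $|X|\le2\langle\tau\rangle/h$ on its support, such that $\|e^{\kappa_0|X|}\varphi\|\le C$ and
\[
\|e^{\kappa_0|X|}(P(s_\tau)-E-ih\partial_\tau)\varphi\|\le Ce^{-c/h}\langle\tau\rangle^{-2}.
\]
In the norm $\|e^{\kappa_0|X|}\cdot\|$, the vector $\varphi(\tau)$ tends to $\phi$ as $\tau\to-\infty$ and to a vector of $\Ran\Pi$ as $\tau\to+\infty$. It tends to $e^{idA_\infty-\kappa d}\phi$ as $(h,\tau)\to0$.
\end{lemma}

\begin{proof}
Fix $\kappa_0<\kappa_1<\kappa$ and let $\mathcal K^l=\{u\mid e^{\pm\kappa_1X}u\in H^l\}$. By Lemma~\ref{lem-CT}, $\Pi$ and the reduced resolvent $\cR$ of $H$ at $E$ map $\mathcal K^0$ to $\mathcal K^2$. Put $X_\delta=X1_{\{|X|\le\delta/h\}}$. Then $|hX_\delta|\le\delta$, while $\Pi X_\delta$ and $X_\delta\Pi$ are uniformly bounded on $\mathcal K^0$. For $\varphi_0\in\Ran\Pi$ and $\varphi_1\in\ker\Pi$, the equation $(H-E-h\EE X_\delta-ih\partial_s)(\varphi_0+\varphi_1)=0$ is equivalent to
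\[
\partial_s\varphi_0=i\EE\,\Pi X_\delta(\varphi_0+\varphi_1),\qquad
\varphi_1=h\EE\,\cR X_\delta(\varphi_0+\varphi_1)+ih\cR\partial_s\varphi_1 .
\]
We seek $\varphi_1$ holomorphic in a strip $|\IM s|<\varsigma$, where $\sigma_*+1\le\varsigma\le\sigma_*+2$, and use the norm $\sup\langle s\rangle^2\|\varphi_1\|_{\mathcal K^2}$.

We solve the first equation exactly with $\varphi_0(-\infty)=\phi$. This makes $\varphi_0$ a bounded affine function of $\varphi_1$. The second equation becomes
\[
\varphi_1=f_0+T_0\varphi_1+ih\cR\partial_s\varphi_1,\qquad f_0=\OO(h),\quad\|T_0\|\le C(\delta+h),
\]
uniformly in $\varsigma$. We fix $\delta$ so that $\|T_0\|\le1/2$ for small $h$, and take
\[
\varphi_1=\sum_{n<n_0}\bigl(ih(1-T_0)^{-1}\cR\partial_s\bigr)^n(1-T_0)^{-1}f_0 .
\]
Shrink the strip by $1/n_0$ at each step. By Cauchy's estimate, the $n$-th term is at most $Ch(C_1hn_0)^n$. For $n_0=\lfloor1/(2C_1h)\rfloor$ we get $\varphi_1=\OO(h)$, and the second equation holds with an error $\OO(2^{-n_0})$. The first equation and Assumption~\ref{asm-2}(ii) then give $\varphi_0=e^{id(A(s)+A_\infty)}\phi+o(1)$.

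Now set $\varphi(\tau)=\zeta(hX/\langle\tau\rangle)(\varphi_0+\varphi_1)(s_\tau)$, where $\zeta\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. The additional errors are $h\EE(X-X_\delta)\varphi$, supported in $|X|\ge\delta/h$, and commutators with $\zeta$, supported in $|X|\ge\langle\tau\rangle/h$. They satisfy the stated bound because $\kappa_1>\kappa_0$.
\end{proof}

We define
\begin{equation}\label{Psi}
\Psi=\frac ih\int_{-\tau_0}^{\tau_0}e^{-iE\tau/h}U(0,\tau)W_\tau K\varphi(\tau)d\tau ,
\end{equation}
and write $\Psi_+$ for the final state of the solution $U(s,0)\Psi$.

\begin{prop}\label{reduction}
If $\ve$ in Lemma~\ref{lem-K} is small enough, then for some $c>0$,
\[
\|1_{[\Sigma,\infty)}(H)(\psi_+-\Psi_+)\|\le Ce^{-(S+c)/h}.
\]
\end{prop}

\begin{proof}
Let $\chi$ be as in Proposition~\ref{apriori}. We call a quantity negligible if it is $\OO(e^{-(S+c-C\ve)/h})$ uniformly in $\chi$, with $c>0$ and $C$ independent of $\ve$. Put
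\[
f=e^{-iEs_\tau/h}\varphi(\tau),\qquad f_1=(P(s_\tau)-ih\partial_\tau)f .
\]
The function $(\chi(\bar s_\tau),f)$ has derivative $\frac ih(\chi(\bar s_\tau),f_1)$. By \eqref{limits} and \eqref{amp}, it tends to $(\chi_+,\psi_+)$ at $-\infty$ and to $0$ at $+\infty$. Therefore
\begin{equation}\label{red1}
(\chi_+,\psi_+)=-\frac ih\int_\RR(\chi(\bar s_\tau),f_1)d\tau .
\end{equation}
The part $|\tau|\ge\tau_0$ is negligible by \eqref{pair}, \eqref{kappa0}, Proposition~\ref{apriori} and Lemma~\ref{lem-super}.

Let $|\tau|\le\tau_0$, and let $m$ be either $0$ or $m(\tau)$. We apply Lemma~\ref{lem-K} with $F=(\beta-m)X_R$. Since $\partial_\sigma\beta=\RE\EE$, we have $\partial_tF+h\RE\EE X=\OO(h)$. Also $|\beta-m|\le\kappa$. Hence
\begin{multline}\label{shift}
\|e^{(\beta(\tau,\sigma)-m)X}U_K(\tau+i\sigma,s_\tau)u\|\\
\le C\exp\Bigl(\frac1h\int_\sigma^{\sigma_*}\bigl(\ve-\Sigma+\tfrac12(\beta-m)^2\bigr)\Bigr)\|e^{(\beta(\tau,\sigma_*)-m)X}u\| .
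\end{multline}
Take $m=m(\tau)$. Since $\beta$ increases with $\sigma$, its mean over $[\sigma,\sigma_*]$ is at least $m$. Thus $\int_\sigma^{\sigma_*}(\beta-m)^2\le\int_\sigma^{\sigma_*}(b^2-c_1^2)$. As $K$ has compact support, \eqref{kappa0} gives
\begin{equation}\label{return}
\|KU_K(\tau+i\sigma,s_\tau)u\|\le C\exp\Bigl(\frac1h\int_\sigma^{\sigma_*}\bigl(\ve-\Lambda(b)-\tfrac12c_1^2\bigr)\Bigr)\|e^{\kappa_0|X|}u\| .
\end{equation}
The weight on the right is the one in which $f_1$ is exponentially small.

Duhamel's formula on the vertical segment reads
\[
(\chi(\bar s_\tau),f_1)=(\chi(\tau),U_K(\tau,s_\tau)f_1)+\frac1h\int_0^{\sigma_*}\bigl(\chi(\tau-i\sigma),KU_K(\tau+i\sigma,s_\tau)f_1\bigr)d\sigma .
\]
The last term is negligible by \eqref{return}, Proposition~\ref{apriori} and Lemma~\ref{lem-super}. For the first term, write $U_K=U_K(\tau,s_\tau)$ and $\chi=\chi(\tau)$. Then
\[
-ih\partial_\tau(\chi,U_Kf)=(\chi,U_Kf_1)+(\chi,U_KKf)-(\chi,KU_Kf).
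\]
We integrate this over $[-\tau_0,\tau_0]$. The boundary terms are negligible by \eqref{shift} with $m=0$, together with \eqref{tau0} and \eqref{kappa0}. The last term is negligible by \eqref{return} with $\sigma=0$, thanks to $c_1>0$. Substituting into \eqref{red1}, we find that $(\chi_+,\psi_+)-(\chi(0),\Psi)$ is negligible. Since $(\chi(0),\Psi)=(\chi_+,\Psi_+)$, the claim follows.
\end{proof}

It remains to follow the electron in real time. Let $\cR'$ be the reduced resolvent of $H'$ at $\Sigma$. For $\Gamma\in\Ran\Pi'$, we set $\Gamma_h(s)=(1+h\EE(s)\cR'X')e^{iA(s)D}\Gamma$. Since $\Sigma$ is a discrete eigenvalue of $H'$, this vector is bounded in every polynomially weighted $L^2$ space. A direct calculation gives, in horizontal strips,
\begin{equation}\label{ion}
(H'-\Sigma-h\EE X'-ih\partial_s)\Gamma_h=\OO(h^2).
\end{equation}
We denote the interaction between the first electron and the ion by
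\[
V_1=V(x_1)+\sum_{k\ge2}|x_1-x_k|^{-1}.
\]
With $\hat u(p)=\int e^{-ip\cdot x}u\,dx$, we define a unitary operator $\Phi_h$ on $L^2(\RR^3)$ by
\[
\widehat{\Phi_h\eta}(p)=(2\pi)^{3/2}h^{-3/4}e^{-ip^1\ell(0)/h}\eta(p/\sqrt h).
\]

\begin{lemma}\label{lem-real}
Let $\eta$ be a Schwartz function and $\Gamma\in\Ran\Pi'$. Put $T_s\eta=\iota(U_0(s,0)\Phi_h\eta\otimes e^{iA(s)D}\Gamma)$. For real $s$ with $|s|\le h^{-1/8}$,
\begin{equation}\label{real}
U(s,0)T_0\eta=e^{-i\Sigma s/h+i\int_0^sQ/Y}\,T_s\eta+\OO(h^{1/4}).
\end{equation}
Moreover, $\|1_{[\Sigma,\infty)}(H)(T_0\eta_*)_+\|^2\to N\vartheta\|\eta_*\|^2\|\Gamma\|^2$ as $h\to+0$.
\end{lemma}

\begin{proof}
The packet $U_0(s,0)\Phi_h\eta$ is centered at $h^{-1}Y(s)e_1$ and decays rapidly on the scale $h^{-1/2}\langle s\rangle$. It never returns to the nuclei, because
\[
Y(s)=\ell(0)+\int\varrho(\lambda)\frac{1-\cos\lambda s}{\lambda^2}d\lambda\ge\ell(0)>0 .
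\]
It follows that
\begin{equation}\label{far}
\|(V_1+hQ/Y(s))\,U_0(s,0)\Phi_h\eta\otimes\Gamma_h(s)\|\le Ch^{3/2}\langle s\rangle ,
\end{equation}
and the same holds with $e^{iA(s)D}\Gamma$ in place of $\Gamma_h(s)$. Indeed, Taylor's formula applies where $|x_1-h^{-1}Ye_1|+|x'|\le c/h$. The remaining region contributes $\OO(h^\infty)$ by Hardy's inequality in $x_1$. Since $\iota$ commutes with $P(s)$, Duhamel's formula with \eqref{ion} and \eqref{far} gives \eqref{real}.

Let $s_1=h^{-1/8}$. For $s\ge s_1$, multiplication by $e^{-i(A-A_\infty)X}$ turns the generator into $H[A-A_\infty]$, and $A-A_\infty=\OO(h^\infty\langle s\rangle^{-2})$. The vectors $e^{-itH}T_{s_1}\eta$ are bounded in $H^1$. So the solution with value $T_{s_1}\eta$ at $s_1$ has the final state $e^{is_1H/h}T_{s_1}\eta+\OO(h^\infty)$. It therefore suffices to find the spectral measure of $H$ in $T_{s_1}\eta_*$.

The exchange terms tend to zero, so $(T_{s_1}\eta,T_{s_1}\eta')\to N\|\Gamma\|^2(\eta,\eta')$. By \eqref{far},
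\[
(H-\Sigma)T_{s_1}\eta=T_{s_1}\Bigl[\Bigl(\tfrac12|A_\infty e_1+\sqrt h\,\xi|^2-\frac{hQ}{Y(s_1)}\Bigr)\eta\Bigr]+o(h).
\]
If $A_\infty>0$, the measure concentrates at $\Sigma+A_\infty^2/2$, and the claim follows. If $A_\infty=0$, put $e(\xi)=|\xi|^2/2-Q/Y(\infty)$ and apply the identity to $\eta=(e-z)^{-1}\eta_*$ with $z\notin\RR$. This shows that the spectral measure of $(H-\Sigma)/h$ converges weakly to the image of $N\|\Gamma\|^2\eta_*^2d\xi$ under $e$. The limit has no atom at $0$, so the claim follows again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-2}(ii)]
We substitute $\tau=\sqrt h\,\varsigma$ in \eqref{Psi}. The Fourier transform of $e^{i\kappa^2s_\tau/2h}U_0(0,s_\tau)\delta_0$ is
\[
\exp\Bigl(\frac i{2h}\int_0^{s_\tau}\bigl(\kappa^2+(p+A(s)e_1)^2\bigr)ds\Bigr).
\]
We expand at $s=i\sigma_*$, where $A=i\kappa$, $\partial_sA=\EE_*$ and $\int_0^{i\sigma_*}A=-\ell(0)$. For fixed $\varsigma$, this gives in $L^2$
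\begin{gather*}
e^{i\kappa^2s_\tau/2h}U_0(0,s_\tau)\delta_0=(2\pi)^{-3/2}h^{3/4}e^{-S/h}\bigl(\Phi_h\eta_\varsigma+o(1)\bigr),\\
\eta_\varsigma(\xi)=\exp\bigl(-\tfrac12\sigma_*|\xi|^2-\kappa\xi^1\varsigma-\tfrac12\kappa\EE_*\varsigma^2\bigr).
\end{gather*}
Put $\Gamma=e^{\kappa(D-d)}\phi_\infty$. By Proposition~\ref{main}, Lemma~\ref{lem-super} and \eqref{real}, the integrand in \eqref{Psi} equals
\[
(2\pi)^{-1/2}e^{idA_\infty}(\kappa L)^\nu h^{3/4-\nu}e^{-S/h}\bigl(\iota(\Phi_h\eta_\varsigma\otimes\Gamma)+o(1)\bigr).
\]
The first bound of Proposition~\ref{main} allows dominated convergence in $\varsigma$. Since $\int\eta_\varsigma d\varsigma=(2\pi/\kappa\EE_*)^{1/2}\eta_*$, we obtain
\[
\Psi=\frac{ie^{idA_\infty}(\kappa L)^\nu}{\sqrt{\kappa\EE_*}}\,h^{1/4-\nu}e^{-S/h}\bigl(\iota(\Phi_h\eta_*\otimes\Gamma)+o(1)\bigr).
\]
Thus $\Psi$ consists of a Gaussian electron at rest at the tunnel exit $h^{-1}\ell(0)e_1$ and an ion in its ground space. We have $\|\eta_*\|^2=\pi^{3/2}/(\sigma_*\sqrt{\sigma_1})$. The formula now follows from Proposition~\ref{reduction} and Lemma~\ref{lem-real}.
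\end{proof}

\section{Proof of the main estimate}
Let $|\tau|\le\tau_0$ and $0\le t\le T:=\sigma_*/h$. We set $s(t)=s_\tau-iht$ and write $A(s(t))=\alpha(t)+i\beta(t)$. With a dot denoting $\partial_t$, we have
\[
h\EE=i\dot\alpha-\dot\beta,\qquad\dot\beta\le0,\qquad0\le\beta\le\kappa,\qquad\beta(T)=0 .
\]
We also set
\[
z(t)=\int_0^t\beta\ge c_1t,\qquad B(t)=\frac12\int_0^t\beta^2,\qquad q(t)=\exp\int_1^t\frac{Q}{z}.
\]
Then $q^{\pm1}\le t^C$ for $t\ge1$. Given $u_0\in\mathcal H_N$ with $\|u_0\|\le1$, let $w$ solve
\begin{equation}\label{w}
\partial_tw=-(P(s(t))+K-\Sigma)w,\qquad w(0)=Ku_0 .
\end{equation}
Thus $W_\tau Ku_0=e^{-\kappa^2T/2}w(T)$. We include the limiting case $h=\tau=0$, in which $T=\infty$, $\alpha=0$, $\beta=\kappa$ and $q=t^\nu$. Constants are uniform in $h$, $\tau$ and $u_0$.

We follow the first electron by setting
\[
y=x_1-z(t)e_1,\qquad v(t,y,x')=q^{-1}e^{\beta x_1^1-B}w .
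\]
With $|x'|_1=\sum_{k\ge2}|x_k|$, define
\[
\Omega_t(\mu)=\{|y|\le\mu t,\ |x'|_1\le\mu t\},\qquad\Omega_t'=\Omega_t(2\mu)\setminus\Omega_t(\mu).
\]
Let $0\le J_t\le1$ be a smooth function of $(y,x')/t$, symmetric in $x'$, which equals $1$ on $\Omega_t(\mu)$ and is supported in $\Omega_t(2\mu)$. We use the Gaussian norm from the theory of self-similar heat flows \cite{EK},
\[
\|u\|_t=t^{3/4}\|e^{|y|^2/4t}u\| .
\]

By Assumption~\ref{asm-2}(i), we can fix $\mu_0>0$ such that
\begin{equation}\label{gap}
\tfrac n2(\beta+\mu_0)^2-(\Sigma_n-\Sigma)\le\tfrac12\beta^2-\beta\mu_0\qquad(2\le n\le N,\ 0\le\beta\le\kappa).
\end{equation}
We next fix $\mu>0$ small, then $\ve<\mu^2/64$ together with $R$ and $K$, and finally $t_0$ large. For $t\ge t_0$, we have $K=0$ on $\Omega_t(2\mu)$, and the $N$ sets obtained from $\Omega_t(2\mu)$ by permuting the electrons are disjoint.

The first lemma shows that one electron follows $z(t)e_1$ while the others stay behind.

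\begin{lemma}\label{lem-loc}
For $t_0\le t\le T$, we have $\|1_{\Omega_t'}v\|_t\le Ce^{-ct}$. If $h>0$ is small, then also
\[
\|w(T)-\iota(J_Tw(T))\|\le Ce^{B(T)-cT}.
\]
\end{lemma}

\begin{proof}
For $\xi\in\RR^3$ with $|\xi|\le3\mu$, put $F=\min_jF_j$, where
\[
F_j=(\beta e_1+\xi)\cdot\theta(x_j)+(\beta+\mu_0)\sum_{k\ne j}|\theta(x_k)| .
\]
Since $\partial_\beta F_j\ge X-NR$ and $\dot\beta\le0$, we have $\partial_tF-\dot\beta X\le Ch$. Where no electron other than the $j$-th lies outside the ball of radius $R$, we have $F=F_j$ and $|\nabla F|\le|\beta e_1+\xi|$. Where $n(x)\ge2$, we have $|\nabla F|^2\le n(x)(\beta+\mu_0)^2$. By \eqref{gap}, in both cases
\[
\tfrac12|\nabla F|^2-(\Sigma_{n(x)}-\Sigma)\le\tfrac12|\beta e_1+\xi|^2 .
\]
Lemma~\ref{lem-K} therefore gives
\begin{equation}\label{agmon}
\|e^Fw(t)\|\le C\exp\bigl(B+\xi^1z+\tfrac12|\xi|^2t+\ve t\bigr).
\end{equation}

On $\Omega_t(2\mu)$ we have $F=F_1$, because for small $\mu$ and $t\ge t_0$,
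\[
F_k-F_1\ge(\mu_0-3\mu)|\theta(x_1)|-2(\kappa+\mu_0)|x_k|\ge0 .
\]
Hence $\|1_{\Omega_t(2\mu)}e^{\xi\cdot y+\mu_0|x'|_1}qv\|\le Ce^{|\xi|^2t/2+\ve t}$. We square this and integrate against $e^{-|\xi|^2t}d\xi$ over $|\xi|\le3\mu$. The result is
\[
\|1_{\Omega_t(2\mu)}e^{|y|^2/2t+\mu_0|x'|_1}qv\|\le Ct^{3/4}e^{\ve t}.
\]
On $\Omega_t'$ the exponent on the left is at least $|y|^2/4t+\mu^2t/4$. This proves the first bound.

At $t=T$ we have $\beta=0$, and so
\[
F\ge\xi\cdot\sum_jx_j+(\mu_0-|\xi|)\rho(x)-C,\qquad\rho(x)=\min_j\sum_{k\ne j}|x_k| .
\]
We use \eqref{agmon} with $\xi=0$ and with the six vectors of length $\mu/4$ along the coordinate axes. It shows that $e^{-B(T)}w(T)$ is $\OO(e^{-cT})$ outside the set where $\rho\le\mu T/2$ and $|\sum_jx_j-ze_1|\le\mu T/2$. This set is covered by the permuted copies of $\Omega_T(\mu)$, on which $w=\iota(J_Tw)$.
\end{proof}

On $\Omega_t(2\mu)$ with $t\ge t_0$, equation \eqref{w} becomes $\mathcal Lv=0$, where
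\[
\mathcal L=\partial_t-\tfrac12\Delta_y-i\dot\alpha(y^1+z)+H'-\Sigma-h\EE X'+(V_1+Q/z).
\]
Taylor's formula gives there
\begin{equation}\label{taylor}
|V_1+Q/z|\le Ct^{-2}(1+|y|+|x'|_1).
\end{equation}
Let $G^0=(2\pi t)^{-3/2}e^{-|y|^2/2t}$, so that $\|G^0\|_t$ is constant. Let $\mathcal P_t$ be the orthogonal projection, for the norm $\|\cdot\|_t$, onto $G^0\otimes\Ran\Pi'$.

\begin{lemma}\label{lem-stab}
Let $u$ be locally $C^1$ in $t$ and $H^2$ in $(y,x')$. For $t_0\le t_1\le T$,
\begin{multline*}
\sup_{t_1\le t\le T}\|J_tu\|_t^2+\int_{t_1}^T\|(1-\mathcal P_t)J_tu\|_t^2\frac{dt}t\\
\le C\Bigl[\|J_{t_1}u(t_1)\|_{t_1}^2+\Bigl(\int_{t_1}^T\|J_t\mathcal Lu\|_tdt\Bigr)^2+\int_{t_1}^T\|1_{\Omega_t'}u\|_t^2dt\Bigr].
\end{multline*}
\end{lemma}

\begin{proof}
Put $a=t^{3/4}e^{|y|^2/4t}J_t$. We use the identity
\[
\RE(a^2u,-\Delta u)=\|\nabla(au)\|^2-\||\nabla a|u\|^2 .
\]
The terms containing a derivative of $J_t$ are supported in $\Omega_t'$, and the term $i\dot\alpha(y^1+z)$ does not contribute to the real part. We obtain
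\begin{multline*}
\tfrac12\partial_t\|au\|^2+\bigl(au,(O_t+H'-\Sigma-h\RE\EE X'+V_1+Q/z)au\bigr)\\
\le\|au\|\,\|a\mathcal Lu\|+C\|1_{\Omega_t'}u\|_t^2,
\end{multline*}
where
\[
O_t=-\frac12\Delta_y+\frac{|y|^2}{8t^2}-\frac3{4t}.
\]
This oscillator is non-negative. Its kernel is spanned by $e^{-|y|^2/4t}$, and its gap is $1/2t$. Since $H'$ also has a gap above $\Sigma$, half of $O_t+H'-\Sigma$ controls $ct^{-1}\|(1-\mathcal P_t)J_tu\|_t^2$.

The other half absorbs the perturbations, which we estimate by \eqref{taylor}. From $t^{-2}|y|\le t^{-3/2}+t^{-5/2}|y|^2$ we get $\frac12O_t-Ct^{-2}|y|\ge-C't^{-3/2}$ for large $t$. The terms involving $x'$ are bounded by
\[
Z=C(h+t^{-2})|x'|_1\,1_{\{|x'|_1\le2\mu t\}} .
\]
Since $ht\le\sigma_*$, we have $Z\le C\mu$ with $C$ independent of $\mu$. For small $\mu$, it follows that
\[
Z\le2\Pi'Z\Pi'+2(1-\Pi')Z(1-\Pi')\le C(h+t^{-2})+\tfrac12(H'-\Sigma).
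\]
The total loss $C(h+t^{-3/2})$ has a bounded integral over $[t_0,T]$. Gronwall's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
We begin with the upper bound. The two lemmas give
\begin{equation}\label{bounded}
\sup_{t_0\le t\le T}\|J_tv\|_t^2+\int_{t_0}^T\|(1-\mathcal P_t)J_tv\|_t^2\frac{dt}t\le C,
\end{equation}
and hence $\|w(T)\|\le Ch^{3/4}q(T)e^{B(T)}$. By \eqref{tau0},
\[
B(T)-\kappa^2T/2\le-(S+c\tau^2)/h .
\]
Since $\beta(\tau,\cdot)=b+\OO(\tau^2)$ in $C^1$, we also have
\begin{equation}\label{qT}
\log q(T)=\int_0^{\sigma_*-h}\frac{Q\,d\sigma}{\int_\sigma^{\sigma_*}\beta(\tau,\sigma')d\sigma'}
=\nu\log\frac Lh+\OO(h+\tau^2|\log h|).
\end{equation}
These estimates prove the bound on $\|W_\tau K\|$.

We next compare $v$ with an explicit approximate solution. With $\bar\alpha(t)=t^{-1}\int_0^t\alpha$, put
\[
G=G^0\exp\Bigl(i(\alpha-\bar\alpha)y^1+i\int_0^t\dot\alpha z\,dt'-\frac12\int_0^t(\alpha(t')-\bar\alpha(t))^2dt'\Bigr).
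\]
It solves $\partial_tG=\frac12\Delta G+i\dot\alpha(y^1+z)G$ with $G(0)=\delta_0$. In particular,
\begin{equation}\label{volkov}
e^{B(T)}G(T,x_1-z(T)e_1)=U_0(\tau,s_\tau)\delta_0 .
\end{equation}
For $g\in\Ran\Pi'$, let $v_g=G\otimes\Gamma_h(s(t))$ with $\Gamma=e^{\kappa D}g$. In the limiting case, $v_g=G^0\otimes g$. Since $|G|\le G^0$, \eqref{ion} and \eqref{taylor} give
\[
\|J_t\mathcal Lv_g\|_t\le C(h^2+t^{-3/2}),\qquad\|1_{\Omega_t'}v_g\|_t=\OO(t^{-\infty}).
\]
Lemmas~\ref{lem-loc} and~\ref{lem-stab}, applied to $v-v_g$, now yield
\begin{equation}\label{compare}
\sup_{t_1\le t\le T}\|J_t(v-v_g)\|_t\le C\|J_{t_1}(v-v_g)(t_1)\|_{t_1}+C_g(t_1^{-1/2}+h).
\end{equation}

From here on we take $u_0=\phi$, and write $w^0$ and $v^0$ in the limiting case. By \eqref{bounded} and $\dim\Ran\Pi'<\infty$, there is $g$ such that $\|J_t(v^0-G^0\otimes g)\|_t\to0$ along a sequence $t\to\infty$. Then \eqref{compare} gives
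\begin{equation}\label{limit}
\lim_{t\to\infty}\|J_t(v^0-G^0\otimes g)\|_t=0 .
\end{equation}
For fixed $t_1$ and $(h,\tau)\to0$, we have $v(t_1)\to v^0(t_1)$ in $L^2_{\rm loc}$ by \eqref{freeze}, and $v_g(t_1)\to G^0\otimes g$. In \eqref{compare} we let first $(h,\tau)\to0$ and then $t_1\to\infty$. This shows that $\|J_T(v-v_g)(T)\|_T\to0$. By Lemma~\ref{lem-loc},
\[
w(T)=q(T)e^{B(T)}\Bigl(\iota\bigl(G(T,x_1-z(T)e_1)\otimes e^{\kappa D}g\bigr)+o(h^{3/4})\Bigr).
\]
In view of \eqref{qT} and \eqref{volkov}, it only remains to prove Theorem~\ref{thm-2}(i) with $\phi_\infty=g/(2\pi\kappa^\nu)$.

Since $H+K\ge\Sigma-\ve>E$, we have
\[
\phi=(H+K-E)^{-1}K\phi=\int_0^\infty e^{-\kappa^2t/2}w^0(t)dt .
\]
Equivalently,
\begin{equation}\label{laplace}
e^{\kappa x_1^1}\phi(x_1,x')=\int_0^\infty t^\nu v^0(t,x_1-\kappa te_1,x')dt .
\end{equation}
Let $x_1=re_1+\sqrt r\,\omega$, with $(\omega,x')$ in a fixed bounded set. On this set $F\ge(\kappa e_1+\xi)\cdot x_1-C$. By \eqref{agmon} with $\xi=\pm\mu e_1/4$, the times with $|\kappa t-r|\ge\mu t/2$ contribute $\OO(e^{-cr})$ to \eqref{laplace}.

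For the other times we have $J_t=1$ on this set when $r$ is large, and we substitute $\kappa t=r+\sqrt r\,\varsigma$. By \eqref{bounded}, the norm of $r^{3/2}v^0$ in $L^2(d\omega\,dx')$ is at most $Ce^{-c\varsigma^2}$. By \eqref{limit}, for fixed $\varsigma$,
\[
r^{3/2}v^0\to(\kappa/2\pi)^{3/2}e^{-\kappa|\omega-\varsigma e_1|^2/2}g .
\]
Dominated convergence gives
\[
r^{1-\nu}e^{\kappa x_1^1}\phi\to\frac{1}{2\pi\kappa^\nu}e^{-\kappa|\omega_\perp|^2/2}g,\qquad\omega_\perp=(\omega^2,\omega^3).
\]
Since $|x_1|-x_1^1\to|\omega_\perp|^2/2$ and $|x_1|/r\to1$, this is the required statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-3}]
For $N\le2$, the ground state is a positive symmetric function times a constant spin vector, and the spatial factor is unique. So Assumption~\ref{asm-2}(ii) holds. Condition (i) is empty for $N=1$. For $N=2$ it reads $E>2\Sigma$, which holds because the repulsion is strictly positive.

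We drop the spin vector and consider the limiting case $h=\tau=0$. The semigroup $e^{-t(H+K)}$ has a continuous, strictly positive kernel, since the potential is of Kato class \cite{Sim}. As $K\phi\ge0$ is not zero, $w^0(t)$ is continuous and strictly positive for $t>0$.

Let $g_1>0$ be the ground state of the ion, with $g_1=1$ if $N=1$. For $t_1\ge t_0$, let $w_1$ solve the equation in \eqref{w} for $t\ge t_1$ with
\[
w_1(t_1)=\iota\bigl(J_{t_1}qe^{B-\kappa x_1^1}G^0\otimes g_1\bigr)\ge0 .
\]
For $N=2$, \eqref{gap} gives $\kappa+\mu_0<\sqrt{-2\Sigma}$, so $e^{(\kappa+\mu_0)|x'|}g_1\in L^2$. We also have $\|e^{\xi\cdot y}G^0\|\le Ce^{|\xi|^2t/2}$ and $q\le Ce^{\ve t}$. Hence $w_1$ satisfies \eqref{agmon} at $t=t_1$ with a constant independent of $t_1$. By Lemma~\ref{lem-K}, it does so for all $t\ge t_1$.

The first bound of Lemma~\ref{lem-loc} and the estimate \eqref{compare} therefore apply to the corresponding function $v_1$. They give
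\[
\sup_{t\ge t_1}\|J_t(v_1-G^0\otimes g_1)\|_t\le Ct_1^{-1/2}.
\]
We fix $t_1$ so large that $\liminf_{t\to\infty}\|J_tv_1\|_t>0$. The function $w_1(t_1)$ is bounded and compactly supported, so $w^0(t_1)\ge cw_1(t_1)$ for some $c>0$. By positivity of the semigroup, $v^0\ge cv_1\ge0$ for all $t\ge t_1$. Then \eqref{limit} shows that $g\ne0$, that is, $\phi_\infty\ne0$.
\end{proof}

\end{document}
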